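\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\EG}{\mathbf E_G}
\renewcommand{\P}{\mathbb P}
\newcommand{\Risk}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\renewcommand{\d}{\,\mathrm d}

\begin{document}

\title[Unconditional Convergence in the Mean Field Regime]{Unconditional Convergence of Gradient Descent Training for Two-layer Networks with Normalized Inputs in the Mean Field Regime}
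\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mean field gradient flow of a two-layer network with Gaussian initialization minimizes the population risk when the inputs have a bounded density on the unit sphere of $\R^d$, $d\ge4$. For ReLU activation, this holds for cross-entropy classification with arbitrary deterministic labels. The rate is polynomial under a mild condition on the class boundaries, and its exponent is independent of $d$ if the classes are separated. If ReLU is mollified by a Gaussian of arbitrarily small width, the risk converges to the Bayes risk for every label distribution and every convex loss with Lipschitz gradient, including least squares. Both layers are trained without noise or regularization. We assume neither convergence of the flow nor a Morse-Sard property.
\end{abstract}

\maketitle

\section{Introduction}

Gradient descent moves the parameter distribution of a wide two-layer network along a Wasserstein gradient flow. The risk is not convex in this geometry, and the flow has many stationary points which are not optimal. The basic question of the mean field theory is whether the flow nevertheless reaches the Bayes risk from a standard random initialization.

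The known general answers are conditional. Chizat and Bach \cite{CB18} show that \emph{if} the parameter distribution converges, then its limit is optimal. For ReLU networks, Wojtowytsch \cite{Woj} weakens the hypothesis to convergence of the velocity potential and asks whether this hypothesis holds. Both results also require an unverified property of Morse-Sard type. In this article we dispense with these hypotheses for normalized inputs. Informally, the main results are as follows.

\begin{theorem*}
Let the inputs have a bounded density on the unit sphere of $\R^d$, $d\geq 4$. Let $\pi_t$ be a Wasserstein gradient flow of
\[
\Risk(\pi)=\int\ell\big(f_\pi(x),y\big)\d\P,\qquad f_\pi(x)=\int a\,\sigma(w\cdot x+b)\d\pi(a,w,b),
\]
starting at any non-degenerate Gaussian.
\begin{enumerate}
\item If $\sigma$ is ReLU, $\ell$ is the cross-entropy and the label is any measurable function of the input, then $\Risk(\pi_t)\to0$. Moreover $\Risk(\pi_t)=O(t^{-1/(60d)})$ if the classes have Lipschitz boundaries, and $\Risk(\pi_t)=O(t^{-1/35})$ if they are at positive distance from each other.
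\item If $\sigma$ is the convolution of ReLU with a centered Gaussian of any positive variance, and $\ell$ is convex with Lipschitz gradient, then $\Risk(\pi_t)$ converges to the Bayes risk for every label distribution of finite risk.
\end{enumerate}
\end{theorem*}

The first statement also covers the uniform initialization of \cite{Woj}, and both statements carry over to finite networks as their width tends to infinity. For exact ReLU with noisy labels or a regression loss we obtain less: there we prove convergence provided that the second moments of $\pi_t$ remain bounded.

The difficulty is the following. If the risk stalls above the optimum, then at most times there are directions in which a neuron would grow exponentially. These directions may move, and the mass found near them at time $T$ may be as small as $e^{-CT}$. Such a mass needs a time of order $T$ to become visible, and by then the direction may be useless.

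We use neurons which are almost dead. On the sphere, such a neuron is active only on a tiny cap. The center of the cap hardly moves, while its radius responds very slowly to the time integral of the residual near the center. By tuning the initial bias, we can make the neuron wake up at a prescribed time $t^*\le T$, already pointing in a direction of growth. At a fixed level of excess risk, the neurons which do so have mass at least $\exp(-(\log T)^C)$, so they become visible within polylogarithmic time. Since the total dissipation is finite, we can choose $t^*$ so that the residual is almost constant for that long. The resulting growth contradicts the a priori bound on second moments.

Section \ref{s:background} describes the setting, and Section \ref{s:main} contains the statements. Examples follow in Section \ref{s:examples} and open questions in Section \ref{s:conclusion}. The proofs are given in Appendix \ref{s:proofs}.

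\subsection{Related Work}
The mean field description goes back to \cite{CB18,MMN} among others; see \cite{BC} for a survey. Conditional convergence theorems have been extended to classification \cite{CB20} and, recently, to non-homogeneous activations and vector outputs \cite{PPP}. Chizat, Colombo, Colombo and Fern\'andez-Real \cite{CCCF} obtain polynomial rates for bias-free ReLU networks on the sphere, for smooth targets and small initial loss.

Global results are available if noise is added to the dynamics \cite{MMN,HRSS}, in the lazy regime \cite{JGH,COB}, or for special data such as linearly independent training inputs \cite{CVB}. In the other direction, wide ReLU networks can converge to spurious stationary points on finite data sets \cite{BF}, and mean field training is slow in high dimension for general Lipschitz targets \cite{WE}. We know of no published proof that the unmodified flow from a standard initialization minimizes the population risk for a comparably large class of targets.

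Three ingredients come from \cite{CB18,Woj}: the exponential growth of neurons where the potential is negative, the linear bound on second moments, and the combination of a moment identity with the convexity of the loss. Our choice of $t^*$ uses the classical rising sun argument, known in dynamics as Pliss' lemma, and we select a spatial scale by a standard energy increment argument. The new ingredients are the delayed activation of almost dead neurons and, for mollified ReLU, an exact formula for the Jacobian of the flow.

\subsection{Notations and Terminology}
Throughout, $d\ge4$, $n=d-1$, and $\Sp$ is the unit sphere of $\R^d$. Surface measure is written $|A|$ or $\mathrm dx$, and $B(x,s)=\{x'\in\Sp:|x'-x|<s\}$. For $A\subseteq \Sp$, the integral $\int_A\cdot\d\P$ is taken over all data with $x\in A$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\P)$. The variable $G$ is standard normal, with density $\varphi$, distribution function $\Phi$ and expectation $\EG$.

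Constants $c,C>0$ may depend on the dimensions, the activation, the loss, the data, the constants in our assumptions and an upper bound for the second moment of $\pi_0$. They do not depend on time or on the width. The relation $X\asymp Y$ means $cY\le X\le CY$. We freely use the Besicovitch covering theorem, the Lebesgue differentiation theorem, and the weak $L^1$ and strong $L^2$ bounds for the maximal operator $\mathcal M$ on $\Sp$; see \cite[Chapter 2]{Mat}.

\section{Background and Assumptions}\label{s:background}

\subsection{Activation, Loss and Data}
For $\vs\geq0$ let $\sigma_\vs(z)=\EG(z+\vs G)_+$. Thus $\sigma_0$ is ReLU, and we set $\sigma_0'=1_{(0,\infty)}$. A neuron is a vector $\theta=(a,\xi)$ with $a\in\R^K$ and $\xi=(w,b)\in\R^{d+1}$. For a probability measure $\pi$ with finite second moment, put
\[
f_\pi(x)=\int a\,\sigma_\vs(w\cdot x+b)\d\pi,\qquad \Risk(\pi)=\int\ell\big(f_\pi(x),y\big)\d\P .
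\]
Here $\P$ is a probability measure on $\Sp\times\mathcal Y$, and $\mathcal Y$ is a Polish space of labels. We always assume the following.
\begin{itemize}
\item[(P)] The law $\overline\P$ of $x$ has a bounded density $p$ on $\Sp$.
\item[(L)] The loss $\ell:\R^K\times\mathcal Y\to[0,\infty)$ is measurable and $\int\ell(0,y)\d\P<\infty$. For every $y$, the function $\ell(\cdot,y)$ is convex with $L$-Lipschitz gradient $\nabla\ell$.
\end{itemize}
The \emph{Bayes risk} $\Risk^*$ is the infimum of $\int\ell(f(x),y)\d\P$ over measurable $f$. By truncation and dominated convergence, it is also the infimum over continuous $f$.

\subsection{Wasserstein Gradient Flows}
Given a curve $\pi_t$, write $f_t=f_{\pi_t}$. The \emph{residual} and the \emph{velocity potentials} are
\[
\rho_t(x,y)=\nabla\ell\big(f_t(x),y\big),\qquad g_t^\delta(\theta)=\int a\cdot\rho_t\;\sigma_\delta(w\cdot x+b)\d\P\quad(\delta\geq0).
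\]
We define $\nabla g^\delta_t$ by differentiating under the integral, so $\nabla g^0_t=0$ where $\xi=0$. For $k>0$,
\begin{equation}\label{e:scaling}
g_t^\delta(a,w,b)=\EG\, g_t^0(a,w,b+\delta G),\qquad g_t^{k\delta}(k\theta)=k^2g_t^\delta(\theta).
\end{equation}

\begin{definition}
A \emph{gradient flow} is a random, locally absolutely continuous curve $(\theta_t)_{t\ge0}$ with laws $\pi_t$ such that $\E\sup_{t\le T}|\theta_t|^2<\infty$ for all $T$ and, almost surely,
\begin{equation}\label{e:flow}
\dot\theta_t=-\nabla g_t^\vs(\theta_t)\qquad\text{for almost every }t.
\end{equation}
\end{definition}

This is the Lagrangian form of $\partial_t\pi_t=\operatorname{div}(\pi_t\nabla g_t^\vs)$. If the curve is drawn uniformly from $m$ paths, it is the Euclidean gradient flow of a network of width $m$, with time accelerated by the factor $m$. For ReLU, uniqueness may fail at $\xi=0$. Our results hold for every gradient flow.

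Write $\Risk(t)=\Risk(\pi_t)$, $N(t)=\E|\theta_t|^2$ and $D(t)=\E|\nabla g_t^\vs(\theta_t)|^2$. The chain rule applies to $t\mapsto\sigma_\vs(w_t\cdot x+b_t)$ almost everywhere, also for $\vs=0$. Fubini's theorem and the inequality $|\nabla\ell|^2\le2L\ell$ therefore give, for $s\le t$,
\begin{equation}\label{e:energy}
\Risk(s)-\Risk(t)=\int_s^tD,\qquad \|\rho_t\|\le C.
\end{equation}
By the Cauchy-Schwarz inequality,
\begin{equation}\label{e:moment}
\E|\theta_t-\theta_s|^2\le(t-s)\int_s^tD,\qquad N(t)\le C(1+t).
\end{equation}

\subsection{Initial Condition}
We assume $N(0)<\infty$ and, depending on the activation, one of the following conditions for some $\kappa>0$. The first is a quantitative form of the omni-directionality in \cite{Woj}.
\begin{itemize}
\item[(IC1)] If $\vs=0$: for every unit vector $\vartheta=(a,\xi)$ with $|a|\le|\xi|$ and every $\zeta\in(0,1]$,
\[
\pi_0\big(\big\{\theta:\ |\theta|\geq\kappa,\ \big|\theta/|\theta|-\vartheta\big|<\zeta\big\}\big)\geq\kappa\,\zeta^{K+d}.
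\]
\item[(IC2)] If $\vs>0$: the measure $\pi_0$ has a density between $\kappa e^{-|\theta|^2/\kappa}$ and $1/\kappa$.
\end{itemize}

\section{Evolution of the Parameter Distribution}\label{s:main}

\subsection{Existence}
The first lemma does not use (IC1) or (IC2).

\begin{lemma}\label{l:existence}
Every $\pi_0$ with finite second moment is the initial law of a gradient flow. If $\pi^m_t$ are gradient flows and $\pi_0^m\to\pi_0$ in $2$-Wasserstein distance, then there are a subsequence and a gradient flow $\pi_t$ starting at $\pi_0$ such that $\Risk(\pi_t^m)\to\Risk(\pi_t)$ for all $t$.
\end{lemma}

\subsection{Growth of Second Moments}
Excess risk is visible in the time average of the residual, and output weights cannot outgrow inner weights.

\begin{lemma}\label{l:moments}
For every bounded measurable $f^\circ:\Sp\times\mathcal Y\to\R^K$ and all $T>0$,
\begin{equation}\label{e:comparison}
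\Risk(T)\le\int\ell(f^\circ,y)\d\P+\frac{N(0)}{2T}-\frac1T\int_0^T\langle\rho_t,f^\circ\rangle\d t .
\end{equation}
Furthermore, $\E(|a_t|-2|\xi_t|)_+^2\le C$ for all $t\geq 0$.
\end{lemma}

The second assertion allows us to show that the residual varies slowly, even if $N$ is unbounded.

\begin{lemma}\label{l:quiet}
Let $0<\lambda\le1$, $T\geq\lambda^{-3}$ and $1\le\tau\le T$. Every subset of $[0,T]$ of measure at least $\lambda^3T$ contains a time $t^*$ with
\[
\int_{t^*}^{t^*+\tau}\|\rho_t-\rho_{t^*}\|^2\d t\le C\,(\tau/\lambda)^{5/2}\,T^{-1/2}.
\]
\end{lemma}

On such a time interval, neurons with negative potential grow exponentially. No regular values of the potential are needed for this.

\begin{lemma}\label{l:growth}
There is $c_1\in(0,1)$ with the following property. Let $0<\gamma\le1$, and let $\theta_t$ be a solution of \eqref{e:flow} with $\theta_{t^*}\ne0$. Assume that
\[
\int_{t^*}^{t^*+\tau}\|\rho_t-\rho_{t^*}\|^2\d t\le c_1\gamma,\qquad g^0_{t^*}(\theta_{t^*})\le-2\gamma|\theta_{t^*}|^2,\qquad |\theta_{t^*}|\geq\frac{\vs}{c_1\gamma^3}.
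\]
Then $|\theta_{t^*+\tau}|\geq\frac12e^{\gamma\tau}|\theta_{t^*}|$.
\end{lemma}

\subsection{Delayed Activation}
The core of the article is a bound on how long the residual can point, on average, in a fixed direction near a fixed input.

\begin{definition}
Let $T\geq3$, $0<\lambda\le1$ and $0\le r_1<r_2\le1$. A \emph{signal} with these parameters consists of a point $x_0\in\Sp$, a unit vector $e\in\R^K$ and integrable functions $u$ and $M\geq1$ on $[0,T]$ such that
\begin{align}
-\int_{B(x_0,s)}e\cdot\rho_t\d\P&\geq u(t)\,s^n&&\text{for a.e. $t$ and all }s\in[r_1,r_2],\tag{S1}\\
\int_{B(x_0,s)}|\rho_t|^2\d\P&\le M(t)^2s^n&&\text{for a.e. $t$ and all }s>0,\tag{S2}\\
\int_0^Tu\d t&\geq2\lambda\int_0^TM^{3/2}\d t.\tag{S3}
\end{align}
\end{definition}

\begin{proposition}\label{p:key}
There is $c_0>0$ such that the following holds for every signal, with
\[
r=\frac{c_0\lambda^2r_2}{\log T},\qquad\gamma=c_0\lambda r^{d+1}.
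\]
\begin{enumerate}[label=(\alph*)]
\item If $\vs=0$, $r_1=0$ and $|\rho_t|\le C$ for all $t$, then $T\le C\lambda^{-10}\gamma^{-7}(\log T)^5$.
\item If in addition $u\geq0$ and $-e\cdot\rho_t\geq|\rho_t|/2$ holds $\P$-a.e. on $B(x_0,r_2)$ for all $t$, then (a) holds with $r=c_0r_2$ in the definition of $\gamma$.
\item If $\vs>0$ and $r_1\le\gamma^3$, then $T\le\gamma^{-C}$.
\end{enumerate}
\end{proposition}

\subsection{Main Results: Classification}
By \emph{cross-entropy} we mean either $\ell(f,y)=\log\sum_ke^{f_k}-f_y$ with $\mathcal Y=\{1,\dots,K\}$, or $\ell(f,y)=\log(1+e^{-yf})$ with $K=1$ and $\mathcal Y=\{\pm1\}$. If $y=y(x)$ is a function of the input, the distance from $x$ to the other classes is
\[
\operatorname{mar}(x)=\sup\big\{s\geq0:\ \overline\P\big(\{x'\in B(x,s):y(x')\ne y(x)\}\big)=0\big\}.
\]

\begin{theorem}\label{t:relu}
Let $\vs=0$, let $\ell$ be the cross-entropy, and let $y=y(x)$ be measurable. Assume \textup{(P)} and \textup{(IC1)}. Then every gradient flow satisfies $\Risk(t)\to0$. Moreover, $\Risk(t)\le Ct^{-\mu}$ for all $t>0$, where
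\begin{enumerate}
\item $\mu=\alpha/(60d)$ if $\overline\P(\operatorname{mar}<s)\le Cs^\alpha$ for some $\alpha\in(0,1]$ and all $s>0$;
\item $\mu=1/35$ if $\operatorname{mar}\geq c>0$ almost surely.
\end{enumerate}
\end{theorem}

\subsection{Main Results: General Loss and Labels}

\begin{theorem}\label{t:smooth}
Let $\vs>0$ and assume \textup{(P)}, \textup{(L)} and \textup{(IC2)}. Then every gradient flow satisfies $\Risk(t)\to\Risk^*$.
\end{theorem}

For exact ReLU and general labels we need a bound on the trajectory, though not its convergence.

\begin{theorem}\label{t:bounded}
Let $\vs=0$, assume \textup{(P)}, \textup{(L)} and \textup{(IC1)}, and let $\nabla\ell(0,\cdot)$ be bounded. Then every gradient flow with $\sup_tN(t)<\infty$ satisfies $\Risk(t)\to\Risk^*$.
\end{theorem}

\begin{corollary}\label{c:width}
Let $\pi_t^m$ be a gradient flow of width $m$ whose initial neurons are the first $m$ terms of an i.i.d.\ sequence with law $\pi_0$. Under the assumptions of Theorem \ref{t:relu} or Theorem \ref{t:smooth},
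\[
\lim_{m,t\to\infty}\Risk(\pi^m_t)=\Risk^*\qquad\text{almost surely.}
\]
In cases (1) and (2) of Theorem \ref{t:relu}, the bound $\Risk(\pi_t^m)\le C\min\{t,\log m\}^{-\mu}$ holds for all $t>0$ with probability tending to one as $m\to\infty$.
\end{corollary}

\begin{remark}
Perturbing $f_t$ by a multiple of one neuron gives $\Risk^*\le\Risk(t)+kg_t^\vs(\theta)+C_\theta k^2$ for all $k\in\R$, with $C_\theta$ locally bounded. Thus $g_t^\vs\to0$ locally uniformly in all three theorems. In these settings, this answers the question of \cite[Section 5]{Woj} about the uniqueness of the limiting potential.
\end{remark}

\section{Examples}\label{s:examples}

\begin{example}[Data distributions]
The density in (P) may vanish and need not be continuous. If $z$ has a bounded density on the unit ball of $\R^{d-1}$, then $x=(z,\sqrt{1-|z|^2})$ satisfies (P), and the Bayes risk is unchanged. So our results apply to any bounded data with bounded density in dimension at least three, after rescaling and appending one coordinate. Classes with Lipschitz boundaries satisfy case (1) of Theorem \ref{t:relu} with $\alpha=1$.
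\end{example}

\begin{example}[Regression and noisy labels]
For $\ell(f,y)=\frac12|f-y|^2$ and square integrable labels, Theorem \ref{t:smooth} states that $f_t$ converges to the regression function in $L^2(\overline\P)$. No regularity of that function is required. Huber loss and cross-entropy with arbitrary label noise are covered as well. The activation differs from ReLU by at most $\vs/\sqrt{2\pi}$.
\end{example}

\begin{example}[Initial condition]
Every non-degenerate Gaussian satisfies (IC1) and (IC2), whatever its scale. The uniform distribution on $[-1,1]^K\times S^d$ satisfies (IC1), as does the uniform distribution on a box centered at the origin.
\end{example}

\section{Conclusion}\label{s:conclusion}

For normalized inputs, a standard initialization contains enough almost dead neurons to prevent the mean field flow from stalling in the settings above. We leave the following questions open.
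\begin{itemize}
\item Can the moment bound in Theorem \ref{t:bounded} be removed? A ReLU neuron is slow only if its cap is small, so fine oscillations of the residual could trap it. In classification the residual has a sign, and for $\vs>0$ there are slow neurons at every spatial scale.
\item Does Theorem \ref{t:smooth} hold for other smooth activations, such as softplus? Our proof of the second part of Lemma \ref{l:moments} is specific to Gaussian mollification.
\item What are the optimal rates and widths? We have not optimized the exponents. The constants depend on $d$, and the width required in Corollary \ref{c:width} is exponential in a power of the inverse accuracy.
\end{itemize}

\appendix

\section{Proofs}\label{s:proofs}

\subsection{Proofs of the Lemmas}

\begin{proof}[Proof of Lemma \ref{l:existence}]
For an empirical measure, \eqref{e:flow} is a finite system whose right-hand side is continuous as long as $\vs>0$ or all $\xi_i\neq0$. We solve it by Peano's theorem. If $\vs=0$, we freeze any neuron which reaches $\xi=0$. Blow-up is excluded by \eqref{e:moment}. It therefore suffices to prove the second claim.

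By \eqref{e:energy} and Gr\"onwall's lemma, $|\theta_t^m|+|\dot\theta_t^m|\le Ce^{Ct}(1+|\theta_0^m|)$. Hence the laws of the paths are tight. Along a subsequence, Skorokhod's theorem lets us assume that $\theta^m\to\theta$ locally uniformly, almost surely. Since $|\theta_0^m|^2$ is uniformly integrable, the convergence also holds in mean square. Thus $f^m_t\to f_t$ and $\rho_t^m\to\rho_t$ uniformly, and the risks converge.

We may now pass to the limit in the integrated form of \eqref{e:flow}, except in the equation for $\xi$ at times when $\vs=0$ and $\xi_t=0$. But $\xi_t$ is locally Lipschitz, so $\dot\xi_t=0$ at almost all such times, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:moments}]
Convexity gives $\Risk(t)\le\int\ell(f^\circ,y)\d\P+\langle\rho_t,f_t-f^\circ\rangle$. Since $g^\vs_t$ is linear in $a$, we have $\frac{d}{dt}\E|a_t|^2=-2\langle\rho_t,f_t\rangle$. Averaging over $[0,T]$ and using that $\Risk$ decreases proves \eqref{e:comparison}.

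Let $Q(\theta)=|a|^2-|\xi|^2$ and $z=w\cdot x+b$. Along \eqref{e:flow},
\[
\frac d{dt}Q(\theta_t)=-2\int a\cdot\rho_t\,\big(\sigma_\vs(z)-z\sigma_\vs'(z)\big)\d\P .
\]
For $\vs=0$ this vanishes. Hence $|a_t|\le|\xi_t|+|a_0|$, which proves the second claim.

For $\vs>0$ we have $\sigma_\vs(z)=z\Phi(z/\vs)+\vs\varphi(z/\vs)$, so $\sigma_\vs-z\sigma'_\vs=\vs^2\sigma_\vs''$. Since $|x|^2+1=2$, we also have $\Delta_\theta g_t^\vs=2\int a\cdot\rho_t\,\sigma_\vs''(z)\d\P$. Thus $\frac d{dt}Q=-\vs^2\Delta_\theta g_t^\vs$. The flow map $X_t$ of \eqref{e:flow} is a diffeomorphism, and Liouville's formula yields
\[
\det DX_t(\theta)=\exp\big(\vs^{-2}[Q(X_t(\theta))-Q(\theta)]\big).
\]
As $\pi_0$ has density at most $1/\kappa$, a change of variables gives
\[
\E\exp\Big(\vs^{-2}\big[Q(\theta_t)-Q(\theta_0)-\tfrac12|\theta_t|^2\big]\Big)\le\frac1\kappa\int e^{-|\theta|^2/(2\vs^2)}\d\theta=C.
\]
Now $Q-\frac12|\theta|^2=\frac12(|a|^2-3|\xi|^2)$ and $v_+\le e^v$ for real $v$. Therefore $\E(|a_t|^2-3|\xi_t|^2)_+\le C+2N(0)$. Finally, $(|a|-2|\xi|)_+^2\le(|a|^2-3|\xi|^2)_+$.
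\end{proof}

\begin{proof}[Proof of Lemma \ref{l:quiet}]
Under surface measure, a coordinate of $x$ has the bounded density $c(1-v^2)^{(n-2)/2}$ on $[-1,1]$. Treating the cases $|b|\le2|w|$ and $|b|>2|w|$ separately, we get $|\{x:|w\cdot x+b|\le s\}|\le Cs/|\xi|$. Write $g^0_t=a\cdot h_t(\xi)$. By (P), \eqref{e:energy} and Cauchy-Schwarz,
\begin{equation}\label{e:holder}
|\nabla h_t|\le C,\qquad|\nabla h_t(\xi)-\nabla h_t(\xi')|\le C\min\{1,|\xi-\xi'|/|\xi|\}^{1/2}.
\end{equation}
So the first order Taylor remainder of $g_t^0$ at $\theta$ with increment $v$ is at most
\[
C|v|^2+C|a||v|\min\{1,|v|/|\xi|\}^{1/2}.
\]
We insert $|a|\le2|\xi|+(|a|-2|\xi|)_+$ and average over shifts of the bias as in \eqref{e:scaling}. This gives
\[
\big|g_t^\vs(\theta+v)-g_t^\vs(\theta)-\nabla g_t^\vs(\theta)\cdot v\big|\le C\big(1+|v|+|\theta|^{1/2}|v|^{1/2}+(|a|-2|\xi|)_+\big)|v|.
\]

Let $s,t\le2T$ and $Y=(\E|\theta_t-\theta_s|^2)^{1/2}\le C\sqrt T$. By (L), the gradient of the loss is co-coercive, so
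\[
L^{-1}\|\rho_t-\rho_s\|^2\le\langle\rho_t-\rho_s,f_t-f_s\rangle=\E[g_t^\vs(\theta_t)-g_t^\vs(\theta_s)]+\E[g_s^\vs(\theta_s)-g_s^\vs(\theta_t)].
\]
Expand the first term at $\theta_t$ and the second at $\theta_s$. H\"older's inequality, \eqref{e:moment} and Lemma \ref{l:moments} give
\begin{equation}\label{e:stability}
\|\rho_t-\rho_s\|^2\le C\big(1+\sqrt{D(s)}+\sqrt{D(t)}+T^{1/4}Y^{1/2}\big)Y.
\end{equation}

The function $t\mapsto D(t)+\frac1\tau\int_t^{t+\tau}D$ has integral at most $2\Risk(0)$. It is therefore at most $C/(\lambda^3T)\le C$ at some point $t^*$ of the given set. For $s=t^*$ and $t\in[t^*,t^*+\tau]$, \eqref{e:moment} gives $Y\le C\tau\lambda^{-3/2}T^{-1/2}$. Integrating \eqref{e:stability} in $t$, we obtain the bound $C\tau^{5/2}\lambda^{-9/4}T^{-1/2}$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:growth}]
Let $g=g^0_{t^*}$ and $\hat\theta=\theta/|\theta|$. Consider the maximal interval $I\subseteq[t^*,t^*+\tau]$ starting at $t^*$ on which
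\[
g(\hat\theta_t)\le-\gamma\qquad\text{and}\qquad|\theta_t|\geq\tfrac12e^{\gamma(t-t^*)}|\theta_{t^*}|.
\]
Since $|g|\le C|a||\xi|$, we have $|\xi_t|\geq c\gamma|\theta_t|$ on $I$. In particular, $g$ is $C^1$ near $\theta_t$. Write $\dot\theta_t=-\nabla g(\theta_t)+|\theta_t|\mathcal E_t$. By \eqref{e:scaling} and \eqref{e:holder}, $|\nabla g_t^\vs-\nabla g^0_t|\le C\vs+C|a|(\vs/|\xi|)^{1/2}$. Hence
\[
|\mathcal E_t|^2\le C\|\rho_t-\rho_{t^*}\|^2+\frac{C\vs}{\gamma|\theta_t|},\qquad\int_I|\mathcal E_t|^2\d t\le Cc_1\gamma\le\gamma
\]
if $c_1$ is small. Let $\nabla^\top$ denote the gradient tangent to the unit sphere of parameter space. By two-homogeneity,
\begin{align*}
\frac d{dt}g(\hat\theta_t)&=\nabla^\top g(\hat\theta_t)\cdot\big(\mathcal E_t-\nabla^\top g(\hat\theta_t)\big)\le\frac{|\mathcal E_t|^2}4,\\
\frac d{dt}\log|\theta_t|&\geq2\gamma-|\mathcal E_t|\geq\gamma-\frac{|\mathcal E_t|^2}{4\gamma}.
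\end{align*}
Thus $g(\hat\theta_t)\le-7\gamma/4$ and $|\theta_t|\geq e^{-1/4}e^{\gamma(t-t^*)}|\theta_{t^*}|$ on $I$. Both defining inequalities are strict, so $I=[t^*,t^*+\tau]$.
\end{proof}

\subsection{Proof of Proposition \ref{p:key}}
We may assume that $T\geq\gamma^{-7}$. Put $\delta=0$ in cases (a) and (b), and $\delta=c_1\gamma^3\le r^2$ in case (c). We study test neurons which solve
\begin{equation}\label{e:test}
\dot\theta=-\nabla g_t^\delta(\theta)
\end{equation}
for the given residual. By \eqref{e:scaling}, these are rescaled solutions of \eqref{e:flow}. The constants $c,C$ in Steps 1--5 do not depend on $c_0$, which we take sufficiently small.

\medskip\noindent\textbf{Step 1: Record times.}
Conditions (S1) and (S2) imply $u\le CM$. With (S3) and Jensen's inequality, this gives $\int_0^TM\le C\lambda^{-2}T$. The function $U(t)=\int_0^t(u-\lambda M^{3/2})$ satisfies $U(T)\geq\lambda T$ and $U'\le CM-\lambda M^{3/2}\le C\lambda^{-2}$. Its running maximum is therefore $C\lambda^{-2}$-Lipschitz, and it is locally constant wherever it differs from $U$. So $U$ equals its running maximum on a set $\mathcal T$ of measure at least $c\lambda^3T$. After removing a null set, every $t^*\in\mathcal T$ satisfies (S1), (S2) and
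\begin{equation}\label{e:record}
u(t^*)\geq\lambda M(t^*),\qquad\int_t^{t^*}u\geq\lambda\int_t^{t^*}M\quad\text{for all }t\in[0,t^*].
\end{equation}
Fix such a time $t^*$.

\medskip\noindent\textbf{Step 2: Coordinates.}
Let $W=|w|$, $\omega=w/W$ and $\eta=W+b$. On the sphere,
\[
z:=w\cdot x+b+\delta G=\eta+\delta G-\tfrac W2|x-\omega|^2 .
\]
This is positive exactly on the cap $A_s=B(\omega,s/\sqrt W)$, where $s=\sqrt{2(\eta+\delta G)_+}$. Equation \eqref{e:test} reads
\begin{equation}\label{e:coordinates}
\begin{gathered}
\dot a=-\EG\int_{A_s}z\,\rho_t\d\P,\qquad\dot w=-\EG\int_{A_s}(a\cdot\rho_t)\,x\d\P,\\
\dot\eta=-\EG\int_{A_s}(a\cdot\rho_t)\big(2-\tfrac12|x-\omega|^2\big)\d\P .
\end{gathered}
\end{equation}

We next introduce the probability $q$ that the cap is non-empty and its typical radius $\varrho$. For $\delta=0$, we only consider $\eta>0$ and put $q=1$ and $\varrho=\sqrt\eta$. For $\delta>0$, put $q=\Phi(\eta/\delta)$ and $\varrho^2=\eta_++\delta^2/(\delta+\eta_-)$. Both $q$ and $\varrho$ are non-decreasing in $\eta$. Define
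\[
V(\eta)=\EG[s^n],\qquad Z(\eta)=\int_\eta^\infty\frac{\mathrm d\eta'}{V(\eta')} .
\]
One should think of $Z$ as the time which the neuron still needs in order to wake up. For every fixed $k\ge0$, uniformly in $\eta$ and $\delta$,
\begin{equation}\label{e:gauss}
\EG[s^k1_{s>0}]\asymp q\varrho^k,\qquad Z\asymp\varrho^2/V\asymp q^{-1}\varrho^{2-n}.
\end{equation}
For $\eta\geq-\delta$, this follows from $q\asymp1$, $\varrho^2\asymp\eta_++\delta$ and $n>2$. For $\eta=-v\delta$ with $v\geq1$, we have $\varrho^2\asymp\delta/v$, and it follows from
\[
\EG[(G-v)^{k/2}1_{G>v}]=\varphi(v)\int_0^\infty j^{k/2}e^{-vj-j^2/2}\d j\asymp\varphi(v)v^{-1-k/2}
\]
and $1+\int_1^vj^{1+n/2}e^{j^2/2}\d j\asymp v^{n/2}e^{v^2/2}$. In particular, $Z$ is a decreasing diffeomorphism onto $(0,\infty)$.

Let $\omega'$ be the component of $\omega$ orthogonal to $x_0$. We use $(a,W,\omega',Z)$ as coordinates on the region $\omega\cdot x_0>0$. Put $Z^*=Z(r^2)$. Let $\beta=c_0\lambda^2$ in cases (a) and (c), and $\beta=1/10$ in case (b). Define the compact set
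\[
\mathcal U=\big\{|a-e|\le\beta,\ |W-1|\le\beta,\ |\omega'|\le\beta\varrho,\ Z^*\le Z\le T^2\big\}.
\]
On $\mathcal U$ we have $\varrho\le2r$ and $|\omega-x_0|\le2\beta\varrho$. In case (c), the bound $c/q\le Z\le T^2$ and the inequality $\gamma\log T\le c_0\lambda$ further give
\begin{equation}\label{e:depth}
\eta_-\le C\delta\sqrt{\log T},\qquad\varrho\geq c\gamma^{3/2}/\log T,\qquad r_1/\varrho\le Cc_0\lambda .
\end{equation}

Since $A_s\subseteq B(x_0,2s+\varrho)$, condition (S2) implies $\int_{A_s}|\rho_t|\d\P\le CM(s+\varrho)^n1_{s>0}$. The component of $x\in A_s$ orthogonal to $\omega$ has length at most $2s$. So \eqref{e:coordinates} and \eqref{e:gauss} show that on $\mathcal U$
\begin{equation}\label{e:speed}
|\dot a|+|\dot W|\le CM\varrho^2/Z,\qquad|\dot\omega|\le CM\varrho^3/Z,\qquad|\dot Z|=|\dot\eta|/V\le CM .
\end{equation}

\medskip\noindent\textbf{Step 3: The evolution of $Z$ in cases (a) and (c).}
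On $\mathcal U$, for every $s>0$,
\begin{equation}\label{e:cap}
-\int_{A_s}a\cdot\rho_t\d\P\geq us^n-CM\Big(\sqrt\beta\,(s+\varrho)^n+r_1s^{n-1}+\frac{s^{n+1}}{r_2}\Big).
\end{equation}
Indeed, the symmetric difference of $A_s$ and $B(x_0,s)$ lies in $B(x_0,2s+\varrho)$ and has measure at most $C\beta(s+\varrho)^n$. By (S2) and Cauchy-Schwarz, the first error term pays for replacing $A_s$ by $B(x_0,s)$ and $a$ by $e$. For $s\in[r_1,r_2]$ we then apply (S1). For the remaining $s$, the last two error terms are at least $s^n$ in total, and we use (S2) and $u\le CM$.

Insert \eqref{e:cap} into \eqref{e:coordinates}. By \eqref{e:gauss} and \eqref{e:depth},
\[
\dot\eta/V\geq2u-CM\big(\sqrt\beta+r_1/\varrho+\varrho/r_2+\varrho^2\big)\geq2u-C\sqrt{c_0}\,\lambda M.
\]
For small $c_0$ we conclude that
\begin{equation}\label{e:clock}
\dot Z\le-2u+\lambda M\qquad\text{on }\mathcal U.
\end{equation}

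\medskip\noindent\textbf{Step 4: A neuron which wakes up at $t^*$, in cases (a) and (c).}
Regard $(a,W,\omega',Z)$ as a point of a Euclidean space. We retract this space onto $\mathcal U$ by first projecting $Z$ onto $[Z^*,T^2]$, and then projecting $a$, $W$ and $\omega'$ onto the corresponding balls. Compose the vector field of \eqref{e:test}, written in these coordinates, with the retraction. The modified field is bounded, continuous in time and Lipschitz in space. For $\delta=0$ the Lipschitz property uses $|\rho_t|\le C$; see Step 6.

Solve the modified equation from $(e,1,0,Z_0)$. The value $Z(t^*)$ depends continuously on $Z_0\in\R$, and $Z(t^*)-Z_0$ is bounded. Hence we can choose $Z_0$ such that $Z(t^*)=Z^*$. For this solution, \eqref{e:record}, \eqref{e:speed} and \eqref{e:clock} give
\begin{equation}\label{e:sandwich}
Z^*+c\lambda\int_t^{t^*}M\le Z(t)\le Z^*+C\int_t^{t^*}M\qquad(0\le t\le t^*).
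\end{equation}
We have $Z^*\asymp r^{2-n}$, $\int_0^TM\le C\lambda^{-2}T$ and $T\geq\gamma^{-7}$. So $Z(t)\in[Z^*,T^2]$, and the retraction does not change $Z$. The lower bound in \eqref{e:sandwich} also gives the crucial estimate
\begin{equation}\label{e:log}
\int_0^{t^*}\frac{M}{Z}\d t\le C\lambda^{-1}\log T.
\end{equation}

For $t'\le t$, \eqref{e:sandwich} implies $Z(t')\geq c\lambda Z(t)$. It follows that $\varrho(t')\le C\varrho(t)/\lambda$. This is clear if $\eta(t')\le\eta(t)$. Otherwise $q(t')\geq q(t)$, and it follows from \eqref{e:gauss} and $n\geq3$. Now \eqref{e:speed} and \eqref{e:log} yield
\[
|a(t)-e|+|W(t)-1|+\frac{|\omega'(t)|}{\varrho(t)}\le Cr^2\lambda^{-2}\log T\le Cc_0^2\lambda^2\le\beta .
\]
Thus the solution never leaves $\mathcal U$. It is a true solution $\vartheta_t$ of \eqref{e:test} on $[0,t^*]$, with $\vartheta_0=(e,x_0,b_0)$ and $|b_0|\le2$.

At time $t^*$ we have $\eta=r^2$ and $\varrho\asymp r$. The layer cake formula, \eqref{e:cap} and \eqref{e:record} give
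\begin{equation}\label{e:arrival}
g^0_{t^*}(\vartheta_{t^*})=\int_0^{\sqrt2r}s\int_{A_s}a\cdot\rho_{t^*}\d\P\d s\le-c\lambda r^{n+2}=-\frac c{c_0}\gamma .
\end{equation}

\medskip\noindent\textbf{Step 5: Case (b).}
Here $s=\sqrt{2\eta}$, and $B(x_0,s/2)\subseteq A_s\subseteq B(x_0,r_2)$ on $\mathcal U$. Moreover $-a\cdot\rho_t\geq|\rho_t|/3$ on $A_s$. By \eqref{e:coordinates} and (S1),
\[
\dot\eta\geq\frac13\int_{A_s}|\rho_t|\d\P\geq cus^n,\qquad|\dot a|+|\dot W|\le C\dot\eta,\qquad|\dot\omega|\le C\sqrt\eta\,\dot\eta .
\]
In particular $\dot Z\le-cu$, and the construction in Step 4 again gives \eqref{e:sandwich} and \eqref{e:log}. Integrating the last two inequalities shows that $|a-e|+|W-1|+|\omega'|/\varrho\le Cr^2\le\beta$. So the solution stays in $\mathcal U$. At time $t^*$, the inner integral in \eqref{e:arrival} is non-positive for all $s\le\sqrt2r$, and at most $-cus^n$ for $s\in[r,\sqrt2r]$. Hence \eqref{e:arrival} holds as well.

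\medskip\noindent\textbf{Step 6: Nearby neurons.}
We bound the Lipschitz constant of $\nabla g_t^\delta$ on the ball of radius $T^{-2}$ around $\vartheta_t$.

Let $\delta=0$. By the formula for the density of a coordinate of $x$, the caps of two neurons in this ball differ by a set of measure at most $C(\eta(t)+T^{-2})^{(n-2)/2}|\xi-\xi'|$. The caps themselves have measure at most $C(\eta(t)+T^{-2})^{n/2}$. Since $|\rho_t|\le C$, the Lipschitz constant is at most $C/Z(t)+C/T$.

Let $\delta>0$. Gaussian tail bounds, \eqref{e:gauss} and \eqref{e:depth} give
\[
|\nabla^2g_t^\delta(\vartheta_t)|\le C\sup_{z\le\eta}(\sigma_\delta'+\sigma_\delta'')(z)\le C\delta^{-1}(1+\eta_-/\delta)\,q\le\gamma^{-C}/Z(t).
\]
Third derivatives on the ball are at most $C\delta^{-2}\le CT$. So the Lipschitz constant is at most $\gamma^{-C}/Z(t)+C/T$.

Put $\Lambda=C\lambda^{-1}\log T$ in cases (a) and (b), and $\Lambda=\gamma^{-C}$ in case (c), with $C$ large. In all cases $\Lambda\geq\log T$. By \eqref{e:log} and Gr\"onwall's lemma, every solution of \eqref{e:test} which starts within $e^{-\Lambda}$ of $\vartheta_0$ stays within $T^{-2}\le\gamma$ of $\vartheta_t$ up to time $t^*$. Since $g^0_{t^*}$ is Lipschitz on bounded sets and $c_0$ is small, \eqref{e:arrival} shows that such a solution satisfies
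\begin{equation}\label{e:neighbors}
|\theta_{t^*}|\geq1,\qquad g^0_{t^*}(\theta_{t^*})\le-2\gamma|\theta_{t^*}|^2.
\end{equation}

\medskip\noindent\textbf{Step 7: Conclusion.}
If $\vs=0$, all positive multiples of these solutions solve \eqref{e:flow}, and we apply (IC1) with $\vartheta=\vartheta_0/|\vartheta_0|$ and $\zeta=e^{-\Lambda}/3$. If $\vs>0$, their multiples by $\vs/\delta$ solve \eqref{e:flow}, and by (IC2) the corresponding initial values have mass at least $\exp(-C\Lambda-C\delta^{-2})\geq e^{-C\Lambda}$. In both cases \eqref{e:neighbors} shows that, with probability at least $e^{-C\Lambda}$, the gradient flow satisfies
\[
|\theta_{t^*}|\geq\max\{c,\vs/(c_1\gamma^3)\},\qquad g^0_{t^*}(\theta_{t^*})\le-2\gamma|\theta_{t^*}|^2.
\]
This holds for each $t^*\in\mathcal T$.

Let $\tau=C'\Lambda/\gamma$ with a large constant $C'$, and suppose that $T\geq C''(\tau/\lambda)^5\gamma^{-2}$ with $C''$ large. Then $\tau\le T$. Lemma \ref{l:quiet}, applied with $c\lambda$ in place of $\lambda$, provides a time $t^*\in\mathcal T$ which satisfies the first hypothesis of Lemma \ref{l:growth}. That lemma and \eqref{e:moment} give
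\[
CT\geq N(t^*+\tau)\geq c\,e^{2\gamma\tau-C\Lambda}=c\,e^{(2C'-C)\Lambda}.
\]
As $\Lambda\geq\log T\geq1$, this is false for large $C'$. Hence $T\le C\Lambda^5\lambda^{-5}\gamma^{-7}$, which is the assertion in all three cases. \qed

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{t:relu}]
Let $e_y$ be the $y$-th basis vector, or $e_y=y$ in the logistic case. Then $|\rho_t|\le2$, $-e_y\cdot\rho_t\geq|\rho_t|/2$ and $\ell(ke_y,y)\le Ke^{-k}$ for $k>0$. Inequality \eqref{e:comparison} with $f^\circ=ke_y$ gives
\begin{equation}\label{e:fano}
\Risk(T)\le Ke^{-k}+\frac CT+k\,\mathrm{err}(T),\qquad\mathrm{err}(T)=\frac1T\int_0^T\!\!\int|\rho_t|\d\P\d t .
\end{equation}

\noindent\textbf{Step 1: A signal.}
Suppose that $\mathrm{err}(T)\geq\eps$ for some $\eps\in(0,1]$. With a small constant $c_2>0$, let
\[
E_t=\Big\{x:\ \int_{B(x,s)}|\rho_t|\d\P\geq c_2\eps s^n\ \text{ for all }s\le1\Big\}.
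\]
By Besicovitch's theorem, $\Sp\setminus E_t$ is covered with bounded overlap by balls which violate this inequality. Hence $\int_{\Sp\setminus E_t}|\rho_t|\d\P\le Cc_2\eps\le\eps/4$.

Let $0\le\nu\le c_2\eps^2/48$, and consider
\[
H=\big\{x:\ \overline\P\big(\{x'\in B(x,s):y(x')\neq y(x)\}\big)\le\nu s^n\ \text{ for all }s\le r_2\big\}.
\]
Assume that $r_2$ is so small that $\overline\P(\Sp\setminus H)\le\eps/8$. Then the time average of $\int_{E_t\cap H}|\rho_t|\d\P$ is at least $\eps/2$. By Fubini's theorem, some $x_0\in H$ lies in $E_t$ for a set of times of measure at least $\eps T/4$.

Put $e=e_{y(x_0)}$. Since $-e\cdot\rho_t\geq\frac12|\rho_t|-3\cdot1_{y\neq y(x_0)}$, condition (S1) holds with $r_1=0$ and
\[
u(t)=\tfrac12c_2\eps\,1_{x_0\in E_t}-3\nu .
\]
The average of $u$ is at least $c_2\eps^2/16$. So (S2) and (S3) hold with $M=C$ and $\lambda=c\eps^2$. Proposition \ref{p:key}(a) yields
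\begin{equation}\label{e:time}
T\le C\eps^{-34}r^{-7(d+1)}(\log T)^5,\qquad r=c\eps^4r_2/\log T.
\end{equation}

\noindent\textbf{Step 2: Convergence.}
Fix $\eps$ and take $\nu=c_2\eps^2/48$. By the Lebesgue differentiation theorem, an admissible $r_2$ exists and does not depend on $T$. Thus \eqref{e:time} fails for large $T$, and $\mathrm{err}(T)\to0$. Letting first $T\to\infty$ and then $k\to\infty$ in \eqref{e:fano} gives $\Risk(T)\to0$.

\medskip\noindent\textbf{Step 3: Rates.}
Take $\nu=0$, so that $H=\{\operatorname{mar}\geq r_2\}$. In case (1), the radius $r_2=(c\eps)^{1/\alpha}$ is admissible. Since $34+35(d+1)\le53d$, \eqref{e:time} gives $T\le C\eps^{-53d/\alpha}(\log T)^C$. In case (2), we take $r_2$ constant and use Proposition \ref{p:key}(b) to obtain $T\le C\eps^{-34}(\log T)^5$.

For $\eps=T^{-\mu}/\log T$, either inequality forces $T\le C$. Hence $\mathrm{err}(T)\le T^{-\mu}/\log T$ for all larger $T$. We conclude by \eqref{e:fano} with $k=\log T$.
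\end{proof}

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Let $\P^x$ be the conditional law of $y$, and put
\[
F_t(x)=p(x)\int\rho_t(x,y)\,\P^x(\mathrm dy),\qquad M_t(x)^2=1+\sup_{s>0}s^{-n}\int_{B(x,s)}|\rho_t|^2\d\P .
\]
Then $\int|F_t|^2\d x\le C$, and the weak $L^1$ maximal inequality gives $\int M_t^{3/2}\d x\le C$. A bar will denote the average over $t\in[0,T]$.

Suppose that $\lim\Risk(t)>\Risk^*$. By \eqref{e:comparison}, there are a continuous $f^\circ:\Sp\to\R^K$ and $\eps>0$ such that
\begin{equation}\label{e:correlation}
-\int\bar F\cdot f^\circ\d x\geq\eps\qquad\text{for all large }T.
\end{equation}

\noindent\textbf{Step 1: Scales at which the residual is almost constant.}
Let $h_0$ be the largest power of two not exceeding $(\log T)^{-2}$, and let $h_{j+1}=h_j^{9d+13}$. Let $\Pi_j$ be the operator which averages over the sets $Q\cap\Sp$, where $Q$ runs through the dyadic cubes of side $h_j$. These partitions are nested, so the differences $(\Pi_{j+1}-\Pi_j)F_t$ are orthogonal in $L^2(\Sp)$. Given an integer $J$, there is therefore $j<J$ with
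\[
\frac1T\int_0^T\!\!\int|(\Pi_{j+1}-\Pi_j)F_t|^2\d x\d t\le\frac CJ .
\]
Put $h=h_j$, $r_1=h^{9d+12}$ and $r_2=h^2$. Write $|B(x,s)|=c_ns^n(1+O(s^2))$, and define
\[
O_t(x)=\sup_{r_1\le s\le r_2}\Big|s^{-n}\int_{B(x,s)}F_t\d x'-c_n\Pi_jF_t(x)\Big|.
\]
To estimate $O_t$, we split $F_t$ into three parts.
\begin{itemize}
\item The part $F_t-\Pi_{j+1}F_t$ has mean zero on every fine cell. The fine cells which meet both $B(x,s)$ and its complement lie in $B(x,2s)$ and have total measure at most $Chs^n$. By Cauchy-Schwarz, this part contributes at most $Ch^{1/2}M_t(x)$.
\item The part $(\Pi_{j+1}-\Pi_j)F_t$ contributes at most $C\mathcal M\big((\Pi_{j+1}-\Pi_j)F_t\big)(x)$.
\item The part $\Pi_jF_t$ is constant on $B(x,r_2)$ unless $x$ lies in the set $\Gamma$ of points within distance $h^2$ of a hyperplane of the coarse grid. We have $|\Gamma|\le Ch$. This part contributes at most $C(h+1_\Gamma)(\mathcal M\Pi_jF_t+|\Pi_jF_t|)$.
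\end{itemize}
By the $L^2$ maximal inequality, $\int\bar O\d x\le C(h^{1/2}+J^{-1/2})$.

\medskip\noindent\textbf{Step 2: A signal.}
The operator $\Pi_j$ is self-adjoint, and $\Pi_jf^\circ\to f^\circ$ uniformly as $T\to\infty$. So \eqref{e:correlation} implies $\int|\Pi_j\bar F|\d x\geq\eps/(2\sup|f^\circ|)$ for large $T$. We can therefore fix $J$ large and $\lambda$ small, independently of $T$, such that for all large $T$
\[
\int\Big(c_n|\Pi_j\bar F|-\bar O-2\lambda\overline{M^{3/2}}\Big)\d x>0 .
\]
Choose a point $x_0$ where the integrand is positive, and put
\[
e=-\frac{\Pi_j\bar F(x_0)}{|\Pi_j\bar F(x_0)|},\qquad u(t)=-c_n\,e\cdot\Pi_jF_t(x_0)-O_t(x_0),\qquad M(t)=M_t(x_0).
\]
This is a signal. For large $T$, the parameters of Proposition \ref{p:key} satisfy $r\geq h^3$ and $\gamma\geq h^{3d+4}$, so $r_1\le\gamma^3$. Part (c) gives $T\le h_J^{-C}$. Since $J$ is fixed, the right-hand side is at most a fixed power of $\log T$. This is a contradiction for large $T$.
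\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bounded}]
The functions $f_t$ are uniformly bounded and uniformly Lipschitz. Hence $|\rho_t|\le C$, and the family $\{F_t\}_{t\geq0}$ from the previous proof is totally bounded in the supremum norm. Applying the Lebesgue differentiation theorem to finite nets of this family, we find that
\[
O(x)=\sup_{t\geq0}\ \sup_{s\le r_2}\Big|s^{-n}\int_{B(x,s)}F_t\d x'-c_nF_t(x)\Big|
\]
tends to zero almost everywhere and boundedly as $r_2\to0$.

Suppose that $\lim\Risk(t)>\Risk^*$, so that \eqref{e:correlation} holds. Step 2 of the previous proof, with the identity in place of $\Pi_j$, produces a signal for every large $T$. It has $r_1=0$, and $\lambda$ and $r_2$ do not depend on $T$. Proposition \ref{p:key}(a) bounds $T$ by a constant times a power of $\log T$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:width}]
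Almost surely $\pi^m_0\to\pi_0$ in $2$-Wasserstein distance. Suppose that $\Risk(\pi^{m_k}_{t_k})\geq\Risk^*+\eps$ with $m_k,t_k\to\infty$. By monotonicity of the risk and Lemma \ref{l:existence}, some gradient flow starting at $\pi_0$ has risk at least $\Risk^*+\eps$ at all times. This contradicts Theorem \ref{t:relu} or Theorem \ref{t:smooth}.

For the second claim, let $\zeta_m=m^{-1/(2K+2d)}$. For each dyadic $\zeta\in[\zeta_m/4,1]$, choose a $\zeta$-net of the directions in (IC1). These nets can be chosen with at most $C\sqrt m$ points in total, and each associated set in (IC1) has mass at least $c/\sqrt m$. By Chernoff's bound, with probability tending to one, $\pi_0^m$ gives all these sets at least half their mass. Then $\pi_0^m$ satisfies (IC1) for $\zeta\geq\zeta_m$ with a smaller constant $\kappa$. Its second moment is at most $2N(0)$ with probability tending to one.

The proof of the rate at time $T$ uses (IC1) only in Step 7 of Proposition \ref{p:key}, with $\zeta=e^{-\Lambda}/3$ and $\Lambda\le CT^{2\mu}(\log T)^3\le C\sqrt T$. For $T\le\log m$ and large $m$, this radius exceeds $\zeta_m$. Thus $\Risk(\pi_T^m)\le CT^{-\mu}$ for $T\le\log m$, and the risk does not increase afterwards.
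\end{proof}

\end{document}
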